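\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\A{\mathcal A}
\def\Q{\mathcal Q}
\def\E{\mathscr E}
\def\g{\gamma}
\def\k{\kappa}
\def\e{\varepsilon}
\def\d{\,\mathrm d}
\def\ddt{\frac{\mathrm d}{\mathrm dt}}
\def\ind{\mathbf 1}
\def\supp{\operatorname{supp}}

\begin{document}

\title[The Landau equation with very soft potentials]{The Landau equation with very soft potentials: Optimal pointwise bounds for weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $H$-solution of the homogeneous Landau equation in $\R^3$ with very soft potentials $\g\in[-3,-2)$ is classical for positive times and satisfies
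$$\|f(t)\|_{L^\infty}\le C\big(1+t^{-\frac32}\log(e+1/t)^{-\frac{3\g+10}4}\big),\qquad t>0,$$
where $C$ depends only on $\g$ and on the mass, energy and entropy. The estimate is optimal, including the power of the logarithm. The proof combines a De Giorgi argument with a local estimate of the Fisher information.
\end{abstract}

\maketitle

\section{Introduction}
We consider the spatially homogeneous Landau equation for a density $f=f(t,v)\ge0$,
\begin{equation}\label{L}
\partial_tf=\Q(f,f):=\nabla\cdot\int_{\R^3}|z|^{\g+2}\,\Pi(z)\,\{f_*\nabla f-f\nabla f_*\}\d v_*,\qquad f(0)=f_{\rm in}.
\end{equation}
Here $z=v-v_*$, a star denotes evaluation at $v_*$, and $\Pi(z)$ is the orthogonal projection onto $z^\perp$.

For $-2\le\g<0$, Alonso, Bagland and Lods \cite{ABL} showed that weak solutions satisfy $\|f(t)\|_{L^\infty}\le C_T\max(1,t^{-\beta})$ on $(0,T)$ for some $\beta>0$, provided $f_{\rm in}$ has a moment of order $s>\frac32|\g|$. We prove an estimate of this kind in the remaining range of soft potentials,
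$$-3\le\g<-2,\qquad\k:=-\g-2\in(0,1],$$
which contains the Coulomb case $\g=-3$. It needs no moment beyond the energy, is uniform in time, and has the best possible rate.

\subsection{Notations}
Set $a(z)=|z|^{-\k}\Pi(z)$, $b(z)=\nabla\cdot a(z)=-2|z|^\g z$, and
$$\A=a*f,\qquad\bm b=b*f,\qquad\bm c=\nabla\cdot\bm b,\qquad V=|\cdot|^{-\k}*f .$$
Thus $\Q(f,f)=\nabla\cdot(\A\nabla f-\bm bf)$, and $-\bm c$ equals $2(3+\g)|\cdot|^\g*f$ if $\g>-3$ and $8\pi f$ if $\g=-3$. Unless otherwise stated, $c,C,N$ are positive constants depending only on $\g$. We write $\langle v\rangle=\sqrt{1+|v|^2}$.

\begin{defi}\label{def}
Fix $H_0\in\R$. A weak solution is a nonnegative $f\in\mathcal C([0,\infty);\mathcal D'(\R^3))$ which solves \eqref{L} in the sense of distributions, with $\sqrt f\in L^2_{\rm loc}([0,\infty);H^1_{\rm loc}(\R^3))$ and
$$\int f(t)\d v=1,\qquad\int f(t)|v|^2\d v\le3,\qquad\int f(t)\log f(t)\d v\le H_0\qquad\forall t\ge0.$$
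It is classical on a set if, near this set, $f>0$ and all $v$-derivatives of $f$ and $\partial_tf$ are continuous.
\end{defi}

The normalization of mass and energy can always be achieved by scaling. Every $H$-solution in the sense of Villani is then a weak solution, so weak solutions exist for all data with finite mass, energy and entropy (see Appendix \ref{app}). For $\phi\in\mathcal C^2_c(\R^3)$,
\begin{equation}\label{weak}
\ddt\int f\phi=\iint ff_*\,\mathcal L\phi,\qquad\mathcal L\phi=\tfrac12a(z):(\nabla^2\phi+\nabla^2\phi_*)+b(z)\cdot(\nabla\phi-\nabla\phi_*).
\end{equation}
Note that $\mathcal L\phi=0$ if $v,v_*$ lie in an open set where $\phi$ is a fixed linear combination of $1,v,|v|^2$. Also $|\mathcal L\phi|\le C\|\nabla^2\phi\|_\infty|z|^{-\k}$, so that
\begin{equation}\label{flux}
\Big|\ddt\int f\phi\Big|\le C\|\nabla^2\phi\|_\infty\int_{\supp\phi}fV .
\end{equation}

\subsection{The role of the truncated potential}
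The $\e$-Poincar\'e inequality of \cite{ABL} makes the reaction term $-\bm cf$ a perturbation of the diffusion. For $\g<-2$ the physical bounds no longer give such an inequality. We work instead on cylinders adapted to the actual strength of the diffusion. For $R>0$ let
$$M_R(t,x)=\int_{B_R(x)}f,\qquad P_R(t,x)=\int\frac{f(t,v)\d v}{(R+|v-x|)^\k},\qquad D_R(t,x)=\int_{|v-x|\ge R}\frac{f(t,v)\d v}{|v-x|^\k},$$
and $T_R=R^2/P_R$. We omit $x$ when $x=0$. The function $P_R$ is continuous in $t$ and decreasing in $R$, while $R^\k P_R$ is increasing in $R$. Moreover
$$M_R\le2R^\k P_R,\qquad D_R\le2P_R,\qquad P_R(t,y)\le(1+|x-y|/R)P_R(t,x).$$
For $R,p>0$, the \emph{rescaling with parameters $(R,p)$} about $(t_0,x)$,
\begin{equation}\label{scal}
\tilde f(t,v)=p^{-1}R^{3-\k}f(t_0+p^{-1}R^2t,\,x+Rv),
\end{equation}
preserves the equation. It gives $\tilde P_\rho=P_{\rho R}/p$, $\tilde D_\rho=D_{\rho R}/p$ and $\tilde M_\rho=M_{\rho R}/(pR^\k)$. A \emph{solution} will mean a weak solution or a rescaling of one.

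Narrow Maxwellians are stationary, so a concentration of mass need not spread by itself. It spreads under the diffusion $D_R$ produced by the other particles, and this is the origin of the rate $t^{-3/2}$.

\subsection{Main results}
Let
$$\Phi(t)=1+t^{-\frac32}\,\log\big(e+\tfrac1t\big)^{-\frac{3\g+10}4}.$$

\begin{theo}\label{main}
Let $-3\le\g<-2$. Every weak solution of \eqref{L} is classical on $(0,\infty)\times\R^3$, and there is $C$ depending only on $\g$ and $H_0$ such that
\begin{equation}\label{bound}
\|f(t)\|_{L^\infty}\le C\,\Phi(t)\qquad\forall t>0 .
\end{equation}
\end{theo}

Since $-\frac32\log(2\pi e)$ is the least entropy allowed by our normalization, the next result shows that \eqref{bound} cannot be improved.

\begin{theo}\label{opt}
Let $-3\le\g<-2$ and $H_0>-\frac32\log(2\pi e)$. There is $c=c(\g,H_0)>0$ such that, for every $t>0$, some weak solution with $f_{\rm in}\in\mathcal C_c^\infty(\R^3)$ satisfies $\|f(t)\|_{L^\infty}\ge c\,\Phi(t)$.
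\end{theo}

In the Coulomb case the exact short-time rate is therefore $t^{-3/2}|\log t|^{-1/4}$. We do not prove that $f_{\rm in}$ determines the weak solution uniquely. The proof of Theorem \ref{main} has three steps.
\begin{itemize}
\item A De Giorgi argument shows that $f$ can be large at a point only if, at each scale $R$, the mass near this point produces a fixed fraction of $P_R$.
\item This criterion yields spherical shells on which $f$ is bounded. Inside such a shell the Fisher information decays at a rate set by the outer diffusion. Summing over scales gives \eqref{bound} for classical solutions.
\item Weak solutions can be renormalized and also possess such shells. The same Fisher estimate then excludes a first singular time.
\end{itemize}

\subsection{Related literature}
For $-2\le\g<0$, Silvestre \cite{Si} proved the bound $C(1+t^{-3/2})$ for classical solutions, with $C$ depending only on mass, energy and entropy. See \cite{GG,ABL} for weak solutions.

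For very soft potentials, Guillen and Silvestre \cite{GS} proved that the Fisher information decreases, which excludes blow-up of regular solutions. Solutions that are smooth for $t>0$ were then constructed from weighted $L^{3/2}$ data in \cite{GGL}, and from data with finite entropy and additional moments in \cite{Ji,DGGL}. Golding, Gualdani and Loher \cite{GGL} asked, for $\g=-3$, whether the physical quantities alone control $\|f(t)\|_{L^\infty}$, and whether the rate is $1/t$.

The closest result to ours is that of Xu \cite{Xu}, who answered the first question. For $\g=-3$ and smooth, rapidly decaying solutions he proved $\sup_{[\tau,T]}\|f\|_{L^\infty}\le C(H_0,\tau,T)$, with no stated rate. Theorems \ref{main} and \ref{opt} determine the rate, show that it is not $1/t$, and cover all weak solutions and all very soft potentials. For the particular $H$-solutions obtained by Villani's approximation scheme, partial regularity was proved in \cite{GGIV,GIJV}. Weak-strong uniqueness for regular data is in \cite{Ta}. To our knowledge, the regularity of an arbitrary $H$-solution was open.

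Several tools are borrowed. Truncated entropy estimates come from \cite{GGIV}, and Lemma \ref{ent} is a variant of their local form in \cite{GIJV}. The lifting to $\R^6$ and the inequality on the sphere are due to \cite{GS}. The use of the Fisher dissipation to gain regularity is due to \cite{Ji}. The weighted identity \eqref{lie} appears in \cite{Xu}, as does the idea that the high-density part of $f$ supplies the direction of diffusion missing from the background; Lemma \ref{sob} implements this idea differently. Regular shells are a familiar device for the Navier--Stokes equations \cite{CKN,Tao}. Lemma \ref{ren} is a commutator estimate in the spirit of \cite{DL}.

\subsection{Organization of the paper}
Section \ref{s2} contains the local entropy estimates and the De Giorgi argument, and Section \ref{s3} the local Fisher estimate. In Section \ref{s4} we prove \eqref{bound} for classical solutions, and then its optimality. Section \ref{s5} shows that weak solutions are classical, which completes the proof of Theorem \ref{main}. Appendix \ref{app} lists the known results that we use.

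\section{Local entropy estimates}\label{s2}
In this section $f$ is a solution which is classical on $J\times\R^3$, where $J$ is the time interval under consideration.

\subsection{A degenerate Sobolev inequality}
Fix a smooth $\zeta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $0<\e\le\frac12$ write
\begin{equation}\label{split}
|z|^\g=\alpha^0+\alpha^1,\qquad\alpha^1=(|z|^\g-1)\,\zeta(|z|/\e)^2,\qquad a^i=\alpha^i|z|^2\Pi(z),
\end{equation}
and split $\A,\bm b,\bm c,\Q$ accordingly. The function $\alpha^0$ is smooth and $\alpha^0\ge\min(1,|z|^\g)$. If $P_1\le1$, then $\A^0$ and $\bm b^0$ are bounded in $\mathcal C^2(B_1)$ by $C\e^{-N}$. For $v\in B_1$ and $|e|=1$ we have, uniformly in $\e$,
\begin{equation}\label{low}
\A^0(v)e\cdot e\ge c\int_{B_1}f_*\operatorname{dist}(v_*,v+\R e)^2\d v_*+c\int_{|v_*|\ge2}f_*|v_*|^{-\k}|\Pi(z)e|^2\d v_* .
\end{equation}
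For $\phi\in H^1_0(B_1)$ put
$$X(\phi)=\inf_{|w|\ge2}\int|\Pi(v-w)\nabla\phi|^2\d v .$$

\begin{lem}\label{sob}
Let $0\ne\phi\in H^1_0(B_1)$ satisfy $\phi^2\le f$. Then $X(\phi)\ge c\|\phi\|_2^2$, and
$$\A^0\ge c\,\frac{\|\phi\|_2^4}{X(\phi)}\,\mathrm{Id}\ \text{ on }B_1,\qquad\int\A^0\nabla\phi\cdot\nabla\phi\ge c\,D_2^{3/4}\|\phi\|_{10/3}^{5/2}.$$
\end{lem}

\begin{proof}
Fix $|w|\ge2$ and rotate so that $w=-|w|e_3$. The coordinates $y=(v_1,v_2,|v-w|-|w|)$ are bi-Lipschitz on $B_1$, uniformly in $w$, and $\partial_{y_1},\partial_{y_2}$ are orthogonal to $v-w$. By dilating each variable in Sobolev's inequality, $\|\phi\|_6^6\le C\prod_i\|\partial_{y_i}\phi\|_2^2$.

Given a line $\Delta$, choose a unit vector $\nu$ orthogonal to both $\Delta$ and $e_3$, and a point $v_0\in\Delta$. The function $\nu\cdot(v-v_0)$ depends only on $(y_1,y_2)$ and is bounded by $\operatorname{dist}(v,\Delta)$ in absolute value. Apply the one-dimensional Heisenberg inequality in the direction $\nu$ of the $(y_1,y_2)$-plane. Taking the infimum over $w$ in both inequalities gives
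$$\|\phi\|_6^6\le CX(\phi)^2\|\nabla\phi\|_2^2,\qquad\|\phi\|_2^4\le CX(\phi)\int\phi^2\operatorname{dist}(v,\Delta)^2\d v .$$
The second inequality and \eqref{low} prove the first two claims. Consequently $\mathscr D=\int\A^0\nabla\phi\cdot\nabla\phi$ is at least $c\|\phi\|_2^4\|\nabla\phi\|_2^2/X(\phi)$. By \eqref{low} it is also at least $cD_2X(\phi)$. Hence
$$\mathscr D^4\ge cD_2^3\|\phi\|_2^4X(\phi)^2\|\nabla\phi\|_2^2\ge cD_2^3\|\phi\|_2^4\|\phi\|_6^6\ge cD_2^3\|\phi\|_{10/3}^{10}.\qedhere$$
\end{proof}

\subsection{Evolution of the truncated entropy}
For $0<\delta\le1$ we consider the assumption
\begin{equation}\label{H}
P_1(t)\le1\quad\text{and}\quad D_2(t)\ge\delta\qquad\forall t\in J.
\end{equation}
If $\beta$ vanishes near $0$, $\Gamma=f\beta'(f)-\beta(f)$ and $\omega\in\mathcal C_c^2$, integration by parts gives
\begin{equation}\label{ibp}
\begin{split}
-\int\nabla(\omega\beta'(f))\cdot(\A\nabla f-\bm bf)={}&-\int\omega\beta''(f)\A\nabla f\cdot\nabla f\\
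&+\int\beta(f)(\A:\nabla^2\omega+2\bm b\cdot\nabla\omega)-\int\omega\Gamma\bm c .
\end{split}
\end{equation}
The same identity holds for $\A^0,\bm b^0,\bm c^0$. Let $\beta_\ell(f)=f\log_+(f/\ell)-(f-\ell)_+$, and recall that $\beta_\ell(f)\ge(\sqrt f-\sqrt\ell)_+^2$.

\begin{lem}\label{ent}
Assume \eqref{H}. Let $0<\ell\le1$, $\frac18\le\rho<\rho'\le1$ and $\sigma=\rho'-\rho$. Let $\chi$ be a cutoff equal to $1$ on $B_\rho$ and supported in $B_{\rho+\sigma/2}$, with $|\nabla^k\chi|\le C\sigma^{-k}$. Set
$$m=\|f\ind_{f>\ell}\|_{L^1(B_{\rho'})},\qquad Y=\|f\ind_{f>\ell}\|_{L^{5/3}(B_{\rho'})}^{5/4}.$$
Then $\int_{B_{\rho'}}\beta_\ell(f)\le C\ell^{-\frac1{10}}m^{\frac{17}{20}}Y^{\frac15}$ and
$$\ddt\int\chi^2\beta_\ell(f)+c\,\delta^{\frac34}\big\|(\sqrt f-\sqrt\ell)_+\big\|_{L^{10/3}(B_\rho)}^{5/2}\le C\sigma^{-3}\ell^{-\frac1{10}}\big(m^{\frac{17}{20}}Y^{\frac15}+m^{\frac{61}{60}}Y^{\frac{13}{15}}\big).$$
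\end{lem}

\begin{proof}
Use \eqref{split} with $\e=\frac12$. Put $q=\log_+(f/\ell)$ and $n=(f-\ell)_+$, so that $\nabla n=f\nabla q$. Let
$$\mathcal R=\sigma^{-2}\int_{\supp\chi\cap\{f>\ell\}}f(1+q^2)(1+V).$$
With $\phi=\chi(\sqrt f-\sqrt\ell)_+$, identity \eqref{ibp} gives $\int\chi^2q\,\Q^0\le-2\int\A^0\nabla\phi\cdot\nabla\phi+C\mathcal R$. We estimate the first term by Lemma \ref{sob}.

For $\Q^1$, let $U=\chi\nabla q$ and $W=2q\nabla\chi$, so that $\nabla(\chi^2q)=\chi(U+W)$. Writing $f=n+\min(f,\ell)$ in $\bm b^1$, and setting $\bar b=(\nabla\cdot a^1)*\min(f,\ell)$, we get
$$\int\chi^2q\,\Q^1=-\iint ff_*\,\chi(U+W)\cdot a^1(\nabla q-\nabla q_*)+\int(\chi^2\nabla n+f\chi W)\cdot\bar b .$$
Both $\bar b$ and $\nabla\cdot\bar b$ are bounded, since $\nabla^2:a^1$ is a finite measure. So the last integral is at most $C\mathcal R$. In the double integral, insert $\chi(\nabla q-\nabla q_*)=U-U_*-(\chi-\chi_*)\nabla q_*$ and symmetrize. It becomes
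\begin{multline*}
-\frac12\iint ff_*(U-U_*+W-W_*)\cdot a^1(U-U_*)\\
+\frac12\iint(\chi-\chi_*)^2\nabla n\cdot a^1\nabla n_*+\iint f(\chi-\chi_*)W\cdot a^1\nabla n_* .
\end{multline*}
By Young's inequality the first term is at most $C\int fV|W|^2\le C\mathcal R$. In the other two, move the derivatives off $n$ and $n_*$. We have $|\nabla^ka^1|\le C|z|^{-\k-k}$ and $|\chi-\chi_*|\le C|z|/\sigma$, and one of $v,v_*$ lies in $\supp\chi$. So these terms are also at most $C\mathcal R$.

Finally $1+q^2\le C(f/\ell)^{1/10}$ on $\{f>\ell\}$. H\"older's inequality gives
\begin{equation}\label{Vb}
\int_{B_{\rho'}}f^{\frac{11}{10}}\ind_{f>\ell}\le m^{\frac{17}{20}}Y^{\frac15},\qquad V\le C\sigma^{-1}+Cm^{\frac16}Y^{\frac23}\ \text{ on }\supp\chi,
\end{equation}
and both claims follow.
\end{proof}

\begin{cor}\label{gen}
Let $J=[t_0-\tau,t_0]$ with $\tau\le1$.

{\rm(i)} Under \eqref{H},
$$\int_{B_{3/4}}f(t_0)\log_+f(t_0)+\int_{t_0-\frac\tau2}^{t_0}\|f\|_{L^{5/3}(B_{3/4})}^{5/4}\d t\le C\delta^{-6}\tau^{-\frac14},\qquad\int_J\sup_{B_{1/2}}V\d t\le C\delta^{-4}\tau^{\frac16}.$$

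{\rm(ii)} Let $y\in B_{10}$. Assume that, on $J$, $P_1\le1$ and $f$ has mass at least $\mu>0$ in $B_{10}\setminus B_{1/4}(y)$. Then
$$\int_{B_{1/16}(y)}f(t_0)\log_+f(t_0)\le C(\mu,\tau),\qquad\int_J\sup_{B_{1/16}(y)}V\d t\le C\mu^{-4}\tau^{\frac16}.$$
\end{cor}

\begin{proof}
For $s\in[0,1]$ let $u(s)=1+\int_{t_0-(1+s)\tau/2}^{t_0}\|f\|^{5/4}_{L^{5/3}(B_{(3+s)/4})}\d t$. Use Lemma \ref{ent} with $\ell=1$ and a cutoff in time. As $m\le2$, we obtain for $s<s'$
$$\delta^{\frac34}u(s)+\int_{B_{3/4}}\beta_1(f(t_0))\le C(s'-s)^{-3}\big(\tau^{-\frac15}u(s')^{\frac15}+u(s')^{\frac{13}{15}}\big).$$
By Young's inequality, $u(s)\le\frac12u(s')+C(s'-s)^{-23}\delta^{-6}\tau^{-1/4}$. Then (A5) gives $u(\frac12)\le C\delta^{-6}\tau^{-1/4}$, and the first estimate follows.

Apply this estimate on each interval $[t_0-\tau,t_0-\tau+2^{-k}\tau]$. By \eqref{Vb} and H\"older's inequality, the integral of $\sup_{B_{1/2}}V$ over the second half of that interval is at most $C\delta^{-4}(2^{-k}\tau)^{1/6}$. Summing over $k\ge0$ proves (i).

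For (ii), rescale about $y$ with parameters $(\frac18,88)$. Then \eqref{H} holds with $\delta=c\mu$. Cut the new time interval into boundedly many equal pieces of length at most $1$ and apply (i).
\end{proof}

\subsection{Persistence of mass}
The next estimate requires no lower bound on the diffusion.

\begin{prop}\label{pers}
If $P_R(\cdot,x)\le p$ on $J$, then for all $s,t\in J$,
$$M_R(s,x)\le4M_{3R}(t,x)+CpR^\k\,(p|J|R^{-2})^{\frac1{30}}.$$
\end{prop}

\begin{proof}
Rescale to $R=p=1$ and $x=0$, and let $\mu=M_1(s)\le2$. It suffices to show that $M_3\ge\mu/4$ on $J$ when $|J|\le c\mu^{30}$.

Suppose first that $f(s)$ has mass at most $\mu/2$ in $B_5\setminus B_3$. Take $\phi\in\mathcal C_c^\infty(B_5)$ equal to $1-|v|^2/9$ on $B_4$, with $-1\le\phi\le0$ outside $B_3$. Then $\int f(s)\phi\ge\mu/3$. Let $J'\subset J$ be the largest interval containing $s$ on which $\int f\phi\ge\mu/4$. On $J'$ we have $M_3\ge\mu/4$, so Corollary \ref{gen}(ii) applies at each point of $S=\{\frac72\le|v|\le6\}$. If neither $v$ nor $v_*$ is in $S$, then either $\mathcal L\phi=0$, or one point is in $B_{7/2}$ and the other outside $B_6$. Hence $|\ddt\int f\phi|\le C(1+\sup_SV)$. The variation of $\int f\phi$ on $J'$ is thus at most $C\mu^{-4}|J|^{1/6}<\mu/12$, and $J'=J$.

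Otherwise, take a cutoff $\phi_1$ equal to $1$ on $B_1$ and supported in $B_{3/2}$. Take a cutoff $\phi_2$ equal to $1$ on $B_5\setminus B_3$ and supported in $B_6\setminus B_{5/2}$. Both $\int f(s)\phi_i$ are at least $\mu/2$. While both remain at least $\mu/4$, Corollary \ref{gen}(ii) applies at every $y\in\overline B_6$, because $B_{1/4}(y)$ misses one of the two supports. We conclude in the same way, using \eqref{flux}.
\end{proof}

We call $R$ \emph{admissible} at $(t,x)$ if $f$ is classical on $(t-T_R(t,x),t]\times\R^3$.

\begin{cor}\label{cont}
There are $\tau_*\in(0,\frac12)$ and $K_*\ge1$ such that, if $R$ is admissible at $(t,x)$, then
$$K_*^{-1}\le\frac{P_R(s,x)}{P_R(t,x)}\le K_*\qquad\text{for }\ t-\tau_*T_R(t,x)\le s\le t .$$
\end{cor}

\begin{proof}
The sums $\sum_{j\ge0}(2^jR)^{-\k}M_{2^jR}$ and $\sum_{j\ge0}(2^jR)^{-\k}M_{3\cdot2^jR}$ are both comparable to $P_R$. Let $J=[s,t]$ and $p=\max_JP_R$. Since $P_{2^jR}\le p$ on $J$, Proposition \ref{pers} applies at every radius $2^jR$. Summing,
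$$p\le C_0\min_JP_R+C_0\,p\,(p|J|R^{-2})^{\frac1{30}}.$$
Put $K_*=2C_0$. If $p\le2K_*P_R(t,x)$ and $|J|\le\tau_*T_R$ with $\tau_*$ small, the last term is at most $p/2$, so $p\le K_*\min_JP_R$. A continuity argument in $s$ finishes the proof.
\end{proof}

\subsection{De Giorgi's iteration}

\begin{lem}\label{dg}
Assume \eqref{H} on $J=[-\tau,0]$, with $\tau\le1$. If $\sup_JM_{1/4}\le m\le c(\delta\tau)^N$, then $f(0,0)\le m^{1/3}$.
\end{lem}

\begin{proof}
Let $\ell=m^{1/3}$ and
$$\ell_k=\ell(1-2^{-k-1}),\qquad\rho_k=\tfrac18(1+2^{-k}),\qquad t_k=-\tfrac\tau4(1+2^{-k}).$$
Let $m_k,Y_k$ be the quantities of Lemma \ref{ent} at level $\ell_k$ on $B_{\rho_k}$, and set $\E_k=\sup_{[t_k,0]}m_k+\int_{t_k}^0Y_k$. On $\{f>\ell_{k+1}\}$ we have $f\le C4^k(\sqrt f-\sqrt{\ell_k})^2$. So Lemma \ref{ent} and a cutoff in time give, with $\Lambda=C(\delta\tau)^{-N}$,
$$\E_{k+1}\le\Lambda C^k\ell^{-\frac1{10}}\big(\E_k^{21/20}+\E_k^{113/60}\big).$$
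At the first step we use instead $m_0\le m$ and the bound on $\int Y_0$ from Corollary \ref{gen}(i). This gives $\E_1\le\Lambda\ell^{-1/10}m^{17/20}=\Lambda\ell^{49/20}$. By (A6), $\E_k\to0$ provided $\E_1\le c\Lambda^{-20}\ell^2$. This holds when $\ell^{9/20}\le c\Lambda^{-21}$.
\end{proof}

\begin{prop}\label{eps}
There are $\eta,C_*>0$ with the following properties. Let $R$ be admissible at $(t,x)$, and let $P=P_R(t,x)$.

{\rm(i)} If $M_{6R}(t,x)\le\eta R^\k P$, then $f(t,x)\le C_*PR^{\k-3}$.

{\rm(ii)} If $M_{6R}(\cdot,x)\le mR^\k P$ on $(t-T_R,t]$ with $m\le\eta$, then $f(t,x)\le C_*m^{1/3}PR^{\k-3}$.
\end{prop}

\begin{proof}
Rescale about $(t,x)$ with parameters $(R,K_*P)$. Then $K_*^{-2}\le P_1\le1$ on $[-\tau_*,0]$, and $M_2(s)\le4\eta+C|s|^{1/30}$ there by Proposition \ref{pers}. Since $D_2\ge P_1-M_2$, assumption \eqref{H} holds with $\delta=\frac12K_*^{-2}$ on a fixed interval $[-\tau_1,0]$, once $\eta$ is small. Lemma \ref{dg} now gives (ii).

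For (i), let $J=[-\tau,0]$ with $\tau\le\tau_1$, and let $\frac14\le\rho<\rho'\le\frac12$. By \eqref{flux} and Corollary \ref{gen}(i),
$$\sup_JM_\rho\le\eta+C(\rho'-\rho)^{-2}\tau^{\frac16}\sup_JM_{\rho'}.$$
Iterating over $n$ equally spaced radii gives $\sup_JM_{1/4}\le C_n(\eta+\tau^{n/6})$. Choose $n>6N$, with $N$ as in Lemma \ref{dg}, then $\tau$ small, then $\eta$ small. Lemma \ref{dg} applies.
\end{proof}

We say that $R$ is \emph{charged} at $(t,x)$ if $M_{6R}(t,x)>\eta R^\k P_R(t,x)$.

\section{Local estimates of the Fisher information}\label{s3}

\subsection{The differential inequality}
Let $F>0$, $u=\log F$, and let $G$ be a field of symmetric matrices. Set $\mathcal J_G(F)=\int F\,G\nabla u\cdot\nabla u$. For a divergence-free vector field $Z$, also regarded as a derivation, set
$$\mathfrak DG=-ZG+(DZ)G+G(DZ)^{\mathsf T}.$$
One integration by parts along $Z$ gives $\mathcal J_G'(F)[ZF]=\mathcal J_{\mathfrak DG}(F)$. Differentiate this identity in the direction $ZF$, and use $\mathcal J''_G(F)[h,h]=2\int FG\nabla(h/F)\cdot\nabla(h/F)$. The result is
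\begin{equation}\label{lie}
\mathcal J_G'(F)[Z^2F]=\mathcal J_{\mathfrak D^2G}(F)-2\int F\,G\nabla(Zu)\cdot\nabla(Zu).
\end{equation}
This holds for compactly supported $G$, and also on a domain whose boundary is tangent to $Z$.

\begin{prop}\label{fish}
Let $f$ be a solution, classical on $J\times\overline B_1$, and let $\frac12\le\rho<\rho+r\le1$. Assume that on $J$
$$P_1\le1,\qquad M_{1/2}\ge\mu>0,\qquad f\le K\ \text{ on }\{\rho\le|v|\le\rho+r\}.$$
There is a weight $\omega\in\mathcal C_c(B_1)$, $\omega\ge\ind_{B_\rho}$, such that $\mathcal I=\int\omega f|\nabla\log f|^2$ satisfies $\mathcal I'\le C(1+\mathcal I)$. If moreover $D_2\ge\delta>0$ on $J=[-\tau,0]$, with $\tau\le1$, then
$$\mathcal I(0)\le C\delta^{-1}\tau^{-3}.$$
The constants depend only on $\g,\mu,K,r$.
\end{prop}

\begin{proof}
Let $\xi=\nabla\log f$ and $H=\nabla^2\log f$. For $j\ge0$ put $\rho_j=\rho+r(\frac34-2^{-j-1})$ and $\e_j=r2^{-j-3}$. Take cutoffs $\chi_j$ equal to $1$ on $B_{\rho_j}$ and supported in $B_{\rho_j+\e_j}$, and set $\omega_j=\chi_j^2$ and $I_j=\int\omega_jf|\xi|^2$. We claim that, using \eqref{split} with $\e=\e_j$,
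\begin{equation}\label{Ij}
I_j'+\mathscr D_j\le C2^{Nj}(1+I_{j+1}),\qquad\mathscr D_j=\int\omega_jf\operatorname{Tr}(H\A^0H).
\end{equation}

\emph{Step 1: the regular part.} For fixed $v_*$ the fields $Z_k=\sqrt{\alpha^0}\,e_k\times z$, $k=1,2,3$, are divergence-free in $v$, and
$$\Q^0=\sum_k\int f_*\,Z_k^2f\d v_*-\nabla\cdot(\bm b^0f).$$
On $B_1$, the $Z_k$ and their first two derivatives are bounded by $C2^{Nj}\langle v_*\rangle^{-\k/2}$. Apply \eqref{lie} with $G=\omega_j\mathrm{Id}$, and note that $\nabla(Z_k\log f)=HZ_k+(DZ_k)^{\mathsf T}\xi$. The first part of $\Q^0$ then contributes at most $-\mathscr D_j+C2^{Nj}I_{j+1}$ to $I_j'$. The second part contributes
$$\int f\Big(\nabla\cdot(\omega_j\bm b^0)|\xi|^2-2\omega_j(D\bm b^0)\xi\cdot\xi-\omega_j\bm c^0|\xi|^2-2\omega_j\xi\cdot\nabla\bm c^0\Big)\le C2^{Nj}(1+I_{j+1}).$$

\emph{Step 2: the singular part.} On $\R^6$ let $F=ff_*$, $u=\log F$ and $G=\operatorname{diag}(\omega_j(v)\mathrm{Id},\omega_j(v_*)\mathrm{Id})$. Let
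$$\Omega_k=\tfrac12(e_k\times z)\cdot(\nabla_v-\nabla_{v_*}),\qquad Z_k=s\,\Omega_k,\qquad s=2\sqrt{\alpha^1}.$$
The $\Omega_k$ generate rotations of $\R^6$. They are tangent to the spheres $\Sigma$ on which $v+v_*$ and the radius $\varrho=|z|/\sqrt2$ are constant. We regard $s$ as a function of $\varrho$.

With $h=\sum_kZ_k^2F$ we have $\Q^1=\int h\d v_*$. By symmetry, $\Q^1$ contributes $\frac12\mathcal J_G'(F)[h]$ to $I_j'$. Since $F$ is smooth and even in $z$, $|h|+|\nabla h|\le C_f|z|^{-2}$ is integrable. We may therefore apply \eqref{lie} on $\{|z|>\e'\}$ and let $\e'\to0$. It remains to bound from above, on each $\Sigma$ with $|z|\le\e_j$, the integral of
\begin{equation}\label{int}
F\sum_k\Big(\mathfrak D_k^2G\,\nabla u\cdot\nabla u-2G\nabla(Z_ku)\cdot\nabla(Z_ku)\Big).
\end{equation}
Fix $\Sigma$ and let the constant $\bar\omega$ be the minimum of $\omega_j(v)$ on $\Sigma$. Write $G=\bar\omega\,\mathrm{Id}+G_1$. On $\Sigma$ we have $0\le G_1\le C|z|/\e_j$, so $G_1$ can be dropped from the negative term of \eqref{int}.

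Because $|D^iZ_k|\le C|z|^{\g/2+1-i}$, we have $|\mathfrak D_k^2G_1|\le C\e_j^{-1}|z|^{-2}$ on $\Sigma$. This term vanishes unless some point of $\Sigma$ has $v\in\supp\nabla\omega_j$. In that case $v$ and $v_*$ lie in $B_{\rho_{j+1}}$ and in the shell where $f\le K$. The total contribution of $G_1$ is thus at most $CKI_{j+1}$.

For the identity matrix one computes
$$\mathfrak D_k\mathrm{Id}=s'(\Omega_k\otimes\nabla\varrho+\nabla\varrho\otimes\Omega_k),\qquad\mathfrak D_k^2\mathrm{Id}=2s'^2\,\Omega_k\otimes\Omega_k .$$
Also $|\nabla(Z_ku)|^2\ge s^2\varrho^{-2}\sum_i|\Omega_i\Omega_ku|^2$. As $F$ is even on $\Sigma$, inequality (A4) bounds the remaining part of the integral of \eqref{int} by
$$2\bar\omega\Big(s'^2-\frac{19}4\frac{s^2}{\varrho^2}\Big)\int_\Sigma F\sum_k|\Omega_ku|^2 .$$
For $|z|\le\e_j/2$ we have $\varrho|s'|/s=\frac{|\g|}{2(1-|z|^{|\g|})}\le2$, so this is nonpositive. For $\e_j/2\le|z|\le\e_j$ it is at most $C\e_j^{-3}\bar\omega\int_\Sigma F|\nabla u|^2$, which contributes at most $C\e_j^{-3}I_j$ in total. This proves \eqref{Ij}.

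\emph{Step 3: summation.} Let $X=X(\chi_0\sqrt f)$. By Lemma \ref{sob}, $c\le X\le C(1+I_0)$ and $\A^0\ge(c/X)\mathrm{Id}$ on $B_1$. From $I_j=-\int\omega_jf\operatorname{Tr}H+\int f\Delta\omega_j$ we obtain
$$I_j^2\le CX\mathscr D_j+C16^j .$$
Likewise, for $|w|\ge2$ and $\Pi=\Pi(v-w)$,
$$\int\omega_0f|\Pi\xi|^2=-\int\omega_0f\operatorname{Tr}(\Pi H)+\int f\,\nabla^2:(\omega_0\Pi).$$
Hence $X^2\le C\int\omega_0f|\Pi H|^2+C$ for every such $w$, and \eqref{low} gives $D_2X^2\le C\mathscr D_0+C$.

Take $N\ge4$ and $\theta=4^{-N}/2$. By \eqref{Ij} and Young's inequality,
$$I_j'+\tfrac12\mathscr D_j+c\,\frac{I_j^2}X\le\frac{c\,\theta}2\,\frac{I_{j+1}^2}X+C4^{Nj}X .$$
Multiply by $\theta^j$ and sum. With $\omega=\sum_j\theta^j\omega_j$ we find
$$\mathcal I'+cD_2X^2+c\,\mathcal I^2/X\le CX .$$
The first claim follows. If $D_2\ge\delta$, use $CX\le\frac c2\delta X^2+C'/\delta$ and $\delta X^2+\mathcal I^2/X\ge\delta^{1/3}\mathcal I^{4/3}$. Then $y=\delta\mathcal I$ satisfies $y'+cy^{4/3}\le C$, whence $y(0)\le C\tau^{-3}$.
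\end{proof}

\subsection{Regular shells}
We now show that the required shell always exists.

\begin{lem}\label{shell}
Let $f$ be a solution, classical on $[-\tau_0,0]\times\R^3$, with $P_1\le1$ and $M_{1/2}\ge\mu>0$ on $[-\tau_0,0]$. There are $r,\tau,K>0$ depending only on $\g,\mu,\tau_0$, and $\rho\in[\frac34,1-r]$, such that $f\le K$ on $[-\tau,0]\times\{\rho\le|v|\le\rho+r\}$.
\end{lem}

\begin{proof}
Constants may depend on $\mu$ and $\tau_0$. Let $S=\{\frac34\le|v|\le1\}$. Corollary \ref{gen}(ii) gives $\int_Sf(0)\log_+f(0)\le C$ and $\int_{-\tau}^0\sup_SV\le C\tau^{1/6}$.

For small $r$, the set $S$ contains at least $1/(100r)$ disjoint concentric shells of width $15r$. On one of them, $\int f(0)\ind_{f(0)>1/r}\le Cr/|\log r|$. Let $y$ lie in its middle shell of width $r$. By \eqref{flux}, for $-\tau\le t\le0$,
$$M_{6r}(t,y)\le M_{7r}(0,y)+Cr^{-2}\tau^{\frac16}\le Cr^2+\frac{Cr}{|\log r|}+Cr^{-2}\tau^{\frac16}.$$
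On the other hand $\mu/2\le P_r(t,y)\le C/r$ and $r^\k\ge r$. If we choose $r$ small and then $\tau$ small, $r$ is admissible and not charged at $(t,y)$. Proposition \ref{eps}(i) gives $f(t,y)\le Cr^{-4}$.
\end{proof}

\begin{prop}\label{morrey}
Let $R$ be admissible and charged at $(t,x)$. Let $0<\tau\le1$ and $d>0$, and assume $D_{72R}(\cdot,x)\ge d$ on $(t-\tau T_R,t]$. Then, at $(t,x)$,
$$\frac{M_{6\rho}}{\rho^2}\le C\,\frac{R^\k P_R}{\tau^3\,d\,T_R}\qquad\forall\rho\le R .$$
\end{prop}

\begin{proof}
Rescale with parameters $(36R,p)$, where $p=K_*P_R(t,x)$. By Corollary \ref{cont} and Proposition \ref{pers}, the hypotheses of Lemma \ref{shell} hold with $\mu,\tau_0$ depending only on $\g$. Moreover $D_2\ge d/p$ on $[-c\tau,0]$, and $d\le2p$. Proposition \ref{fish} and Sobolev's inequality give $\|\tilde f(0)\|_{L^3(B_{1/2})}\le C\tau^{-3}p/d$. Hence $\tilde M_\sigma(0)\le C\sigma^2\tau^{-3}p/d$ for $\sigma\le\frac12$. Take $\sigma=\rho/(6R)$ and scale back.
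\end{proof}

\section{Appearance of pointwise bounds}\label{s4}

\subsection{The upper bound for classical solutions}
We begin with an estimate in which neither the energy nor the entropy appears.

\begin{theo}\label{loc}
Let $f$ be a solution, classical on $(0,\infty)\times\R^3$. Given $t>0$ and $x\in\R^3$, define $R$ by $T_R(t,x)=t$, and let $d=\inf_{0<s\le t}D_{72R}(s,x)$. Then
$$f(t,x)\le C\max\Big(\frac{R^{\k-1}}t,\ \frac{M_{6R}(t,x)}{(d\,t)^{3/2}}\Big),$$
where $C$ depends only on $\g$.
\end{theo}

\begin{proof}
Quantities without arguments are evaluated at $(t,x)$. Set $\mathcal M(\rho)=\rho^\k P_\rho$, so that $\mathcal M(R)R^{-3}=R^{\k-1}/t$. We may assume $d>0$ and $f(t,x)>2C_*\mathcal M(R)R^{-3}$. The function $\mathcal M(\rho)\rho^{-3}$ decreases from $+\infty$, so there is $R_0<R$ with
$$f(t,x)=2C_*\mathcal M(R_0)R_0^{-3}.$$
Every $\rho\in[R_0,R]$ is admissible, and is charged by Proposition \ref{eps}(i).

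We claim that $M_{6R}\le C\mathcal M(R_0)$. For $\rho\in[R_0,R]$ let $\nu=(M_{160\rho}-M_{80\rho})/\mathcal M(\rho)\le C$. Some $y$ with $80\rho\le|y-x|\le160\rho$ satisfies $M_\rho(t,y)\ge c\nu\mathcal M(\rho)$. By Corollary \ref{cont} and Proposition \ref{pers},
$$M_{3\rho}(s,y)\ge c\nu\mathcal M(\rho),\quad\text{hence}\quad D_{72\rho}(s,x)\ge c\nu P_\rho,\qquad\text{for }0\le t-s\le c\nu^{30}T_\rho .$$
If $\nu>0$, Proposition \ref{morrey} at radius $\rho$ yields
$$\eta\,\frac{\mathcal M(R_0)}{R_0^2}\le\frac{M_{6R_0}}{R_0^2}\le C\nu^{-91}\frac{\mathcal M(\rho)}{\rho^2}\le C\nu^{-91}\Big(\frac\rho{R_0}\Big)^\k\frac{\mathcal M(R_0)}{\rho^2}.$$
Thus $\nu^{91}\le CR_0/\rho$. Since $\mathcal M(\rho)\le M_{80\rho}/\eta$, this gives
$$M_{160\rho}\le\big(1+C(R_0/\rho)^{1/91}\big)M_{80\rho}.$$
Multiply these inequalities over $\rho=2^jR_0\le R$. The product of the factors is bounded, so $M_{6R}\le CM_{80R_0}\le C\mathcal M(R_0)$, as claimed.

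Now apply Proposition \ref{morrey} at radius $R$, with $\tau=1$:
$$\eta\,\frac{\mathcal M(R_0)}{R_0^2}\le C\,\frac{\mathcal M(R)}{d\,t}\le C\,\frac{M_{6R}}{d\,t}\le C\,\frac{\mathcal M(R_0)}{d\,t}.$$
Hence $R_0^2\ge c\,d\,t$. As $\mathcal M(R_0)\le M_{6R}/\eta$, the result follows.
\end{proof}

\begin{proof}[Proof of \eqref{bound} for weak solutions that are classical for $t>0$]
Constants may now depend on $H_0$. By translation in time it is enough to consider $t\le t_0$, with $t_0$ small. Let $L=\log(1/t)$, and let $R,d,\mathcal M$ be as above.

We have $R^{2+\k}=t\mathcal M(R)\le t$, so $72R\le t^{1/4}$. The entropy and energy bounds give, for all $s$,
$$M_{72R}(s,x)\le m_*:=C\min(L^{-1},\langle x\rangle^{-2})\le\tfrac13 .$$
Since $M_3(s,0)\ge\frac23$, both $d$ and $P_R$ are at least $c\langle x\rangle^{-\k}$. The second term in Theorem \ref{loc} is therefore at most
$$Ct^{-\frac32}\langle x\rangle^{\frac{3\k}2}\min(L^{-1},\langle x\rangle^{-2})\le Ct^{-\frac32}L^{\frac{3\k}4-1},$$
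and $1-\frac{3\k}4=\frac{3\g+10}4$.

It remains to treat the case $f(t,x)\le C\mathcal M(R)R^{-3}$. We then have $f(t,x)\le Cm_*^{1/3}\mathcal M(R)^{2/3}R^{-3}$. This is immediate if $m_*>\eta\mathcal M(R)$, and follows from Proposition \ref{eps}(ii) otherwise. Insert $\mathcal M(R)=R^{2+\k}/t$, $m_*\le C\langle x\rangle^{-2}$ and $R^2=tP_R\ge ct\langle x\rangle^{-\k}$:
$$f(t,x)\le Ct^{-\frac32+\frac\k3}\langle x\rangle^{\frac{5\k-2\k^2-4}6}\le Ct^{-\frac32+\frac\k3}\le C\Phi(t).\qedhere$$
\end{proof}

\subsection{Optimality}
The following proof uses Theorem \ref{main}, which is completed in Section \ref{s5} independently of it.

\begin{proof}[Proof of Theorem \ref{opt}]
The mass and energy bounds force $\|f(t)\|_{L^\infty}\ge c$, so we need only consider a small time $t_1$. Let $g\in\mathcal C_c^\infty$ be a probability density with energy less than $3$ and entropy less than $H_0$. Let $\psi\in\mathcal C_c^\infty(B_1)$ be a probability density. With $L=\log(1/t_1)$, put
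$$x=\sqrt L\,e_1,\qquad m=\frac\sigma L,\qquad w^2=t_1L^{-\k/2},\qquad f_{\rm in}=(1-m)g+\frac m{w^3}\,\psi\Big(\frac{v-x}w\Big).$$
As $t_1\to0$, the energy and entropy of $f_{\rm in}$ exceed those of $g$ by $\sigma+o(1)$ and $\frac32\sigma+o(1)$ respectively. Fix $\sigma>0$ small enough for $f_{\rm in}$ to satisfy the bounds of Definition \ref{def}, and let $f$ be a weak solution with this datum. By Theorem \ref{main} and interpolation, $V(t)\le Ct^{-1/2}$ for $t\le1$.

Let $\varrho=\sqrt L/8$ and $S=\{\varrho\le|v-x|\le4\varrho\}$. The datum vanishes on $\{\varrho/2\le|v-x|\le5\varrho\}$. Applying \eqref{flux} twice, with nested cutoffs, gives $\int_Sf(t)\le Ct$. Similarly $M_\varrho(t,x)=m+O(t^{1/2})$.

Take $\phi\ge0$ equal to $|v-x|^2$ on $B_{2\varrho}(x)$ and supported in $B_{3\varrho}(x)$, with $|\nabla^2\phi|\le C$. If neither $v$ nor $v_*$ is in $S$, then either $\mathcal L\phi=0$, or one point is in $B_\varrho(x)$ and $|z|\ge3\varrho$. So for $t\le t_1$,
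$$\ddt\int f\phi\le C\int_SfV+C\varrho^{-\k}M_\varrho(t,x)\le Ct_1^{1/2}+CmL^{-\k/2}\le CmL^{-\k/2}.$$
Hence $\int f(t_1)\phi\le Cmw^2$. By Chebyshev's inequality, $f(t_1)$ has mass at least $m/2$ in a ball of radius $Cw$. Thus $\|f(t_1)\|_{L^\infty}\ge cm/w^3=c\sigma\,t_1^{-3/2}L^{3\k/4-1}$.
\end{proof}

\section{Regularity of weak solutions}\label{s5}
Let $f$ be any weak solution. Constants in this section may depend on $f$ and on the region considered. We write $i(t)=1+\int|\nabla\sqrt f|^2$, the integral being over a sufficiently large ball, so that $i\in L^1_{\rm loc}$. Let $\mathcal B=1+|\cdot|^{-2}*f$. Hardy's inequality on a ball reads
\begin{equation}\label{hardy}
\int_{B_s(v)}\frac{f_*}{|z|^2}\d v_*\le C\int_{B_s(v)}\big(|\nabla\sqrt f|^2+s^{-2}f\big).
\end{equation}
Therefore, locally, $|\bm b|+|\nabla\A|\le C\mathcal B\le Ci$ and $|\A|\le Ci^{1/2}$.

\subsection{Renormalization}

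\begin{lem}\label{ren}
Let $\beta\in\mathcal C^2$ be convex and vanish near $0$, with $\beta''$ compactly supported. Let $0\le\omega\in\mathcal C_c^2$. For all $0<t_1<t_2$,
$$\int\omega\beta(f(t_2))-\int\omega\beta(f(t_1))\le-\int_{t_1}^{t_2}\!\!\int\nabla(\omega\beta'(f))\cdot(\A\nabla f-\bm bf).$$
\end{lem}

\begin{proof}
Let $g=\chi^2f$, where $\chi\in\mathcal C_c^\infty$ equals $1$ within distance $1$ of $\supp\omega$, and let $j=\A\nabla g-\bm bg\in L^1_{t,v}$. Then $\partial_tg=\nabla\cdot j+S$. Here $S$ is the sum of an integrable function and the divergence of an integrable field, both supported away from $\supp\omega$.

Let a subscript $\e$ denote convolution with the probability density $k_\e(z)=c\e^{-3}\langle z/\e\rangle^{-8}$. It satisfies $|\nabla k_\e|\le Ck_\e/(\e+|z|)$. We have
$$\ddt\int\omega\beta(g_\e)=-K_\e(t)+\int\beta'(g_\e)(\omega S_\e-\nabla\omega\cdot j_\e),\qquad K_\e=\int\omega\beta''(g_\e)\nabla g_\e\cdot j_\e .$$
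Since $\beta'$ is bounded, all terms except $K_\e$ pass to the limit.

For a.e.\ $t$ we have $j=\sqrt g\,W$ with $W\in L^2$. The integrand of $K_\e$ is then bounded by $C(|\nabla\sqrt g|^2+|W|^2)_\e$, and so $K_\e(t)\to\int\omega\beta''(f)\nabla f\cdot j$. By Fatou's lemma it suffices to prove $K_\e\ge-Ci$.

For $x\in\supp\omega$, an integration by parts gives
$$\mathcal R(x):=j_\e(x)-\A(x)\nabla g_\e(x)=\int\big[(\A(v)-\A(x))\nabla k_\e(x-v)-2\bm b(v)k_\e(x-v)\big]g(v)\d v .$$
We have $|\A(v)-\A(x)|\le C|v-x|(\mathcal B(v)+\mathcal B(x))$. Splitting the integral which defines $\mathcal B(v)$ at radius $s=|v-x|$ and using \eqref{hardy}, we also get
$$\mathcal B(v)\le C\mathcal B(x)+Ce_s(x),\qquad e_s(x)=\int_{B_{2s}(x)}|\nabla\sqrt f|^2 .$$
Since $k_\e(z)\le C\e$ for $|z|\ge\sqrt\e$, it follows that
$$|\mathcal R|\le Cg_\e\,(\mathcal B+e_{\sqrt\e})+C\e\,i .$$
Where $\beta''(g_\e)\ne0$ we have $g_\e\le C$ and $|\nabla g_\e|\le C/\e$. Moreover $\|\beta''(g_\e)\nabla g_\e\|_2\le Ci^{1/2}$. On $\supp\omega$ we have $\|e_{\sqrt\e}\|_1\le C\e^{3/2}i$, and $\|\mathcal B\|_2\le Ci^{1/4}$ by the Hardy--Littlewood--Sobolev and Sobolev inequalities. As $\A\ge0$,
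$$K_\e\ge-\int\omega\beta''(g_\e)|\nabla g_\e||\mathcal R|\ge-C\big(i^{3/4}+\e^{1/2}i+i\big).\qedhere$$
\end{proof}

\subsection{A regularity criterion}

\begin{lem}\label{wdg}
Let $f$ be a solution and $|J|\le1$. Assume $\A\ge\lambda\,\mathrm{Id}$ on $J\times B_1$, $P_1\le E$ on $J$, and $\int_J\int_{B_1}|\nabla\sqrt f|^2\le E$. Given $\ell>0$, suppose that $\int_J\int_{B_1}f\ind_{f>\ell}$ is small enough in terms of $\g,\lambda,E,\ell$.

{\rm(i)} If $J=[-1,0]$, then $f\le2\ell$ on $[-\frac12,0]\times B_{1/2}$.

{\rm(ii)} If $J=[0,\tau]$ and $f(0)\le\ell$ on $B_1$, then $f\le2\ell$ on $J\times B_{1/2}$.
\end{lem}

\begin{proof}
Here constants depend only on $\g,\lambda,E,\ell$, and $i$ refers to the ball $B_1$. Let $\ell_k=\ell(2-2^{-k})$ and $\rho_k=\frac12(1+2^{-k})$, and set
$$O_k=B_{\rho_k}\cap\{f>\ell_k\},\qquad m_k=\int_{O_k}f,\qquad y_k=|O_k|^{1/3}.$$
Since $\|f\|_{L^3(B_1)}\le Ci$, we have $m_k\le Ci\,y_k^2$ and $|\cdot|^{-1}*(f\ind_{O_k})\le C(m_ki)^{1/2}$.

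Choose a smooth nondecreasing $\varphi$, zero below $\ell_k$ and constant above $\frac12(\ell_k+\ell_{k+1})$, with $\int\varphi'^2=1$ and $\sup\varphi^2\ge c2^{-k}$. Define $\beta$ by $\beta''=\varphi'^2$ and $\beta=0$ near $0$. Then
$$c2^{-k}f\ind_{f>\ell_{k+1}}\le\beta(f)\le f\ind_{f>\ell_k},\qquad f-\beta(f)\le2\ell,\qquad0\le\Gamma\le2\ell\,\ind_{f>\ell_k}.$$
Use Lemma \ref{ren} and \eqref{ibp} with $\omega=\chi^2$, where $\chi=1$ on $B_{\rho_{k+1}}$ and $\chi$ is supported in the ball of radius $\frac12(\rho_k+\rho_{k+1})$. By Sobolev's inequality for $\chi\varphi(f)$, the first term of \eqref{ibp} is at most $-c2^{-k}y_{k+1}+C^{k+1}m_k$.

In the other terms, write $f=n+(f-n)$ inside the coefficients, with $n=\beta(f)\ind_{B_{\rho_k}}$. The part $f-n$ gives coefficients bounded by $C^{k+1}$ on $\supp\chi$, and so contributes at most $C^{k+1}m_k$. The part $n$ contributes at most $Cm_k$ to the term containing $\bm c$. Its contribution to the remaining term is, by symmetrization,
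$$\iint nn_*\mathcal L\omega\le C^{k+1}m_k^{3/2}i^{1/2}.$$
Therefore, in integrated form,
$$\ddt\int\omega\beta(f)+c2^{-k}y_{k+1}\le C^{k+1}\big(m_k+m_k^{3/2}i^{1/2}\big).$$

Let $J_k=[-\rho_k,0]$ in case (i) and $J_k=J$ in case (ii), and set $\E_k=\sup_{J_k}m_k+\int_{J_k}y_k$. By H\"older's inequality,
$$\int_{J_k}m_k\le C\E_k^{2/3}\int_{J_k}i^{1/3}y_k^{2/3}\le C\E_k^{4/3}.$$
In case (i) we average over the starting time in $J_k\setminus J_{k+1}$; in case (ii) we start from $t=0$. We obtain $\E_{k+1}\le C^{k+1}(\E_k^{4/3}+\E_k^{3/2})$. Since $m_0\le2E$, we also obtain $\E_1\le C(\int_Jm_0)^{1/2}$. We conclude by (A6).
\end{proof}

Call $(t,y)$ \emph{regular} if $f$ is bounded on $(t-r,t]\times B_r(y)$ for some $r>0$. By (A2) and Lemma \ref{wdg}(ii), applied after rescaling and with $\tau$ small, $f$ is then bounded in a full neighbourhood of $(t,y)$. In particular the regular set is open. Define
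$$\Theta_r(t_1,y)=\int_{t_1-r^2}^{t_1}\vartheta_r(t)\d t,\qquad\vartheta_r(t)=r^{2-\k}\int_{B_2(y)}\frac{|\nabla\sqrt f|^2}{(r+|v-y|)^2}\d v .$$

\begin{lem}\label{crit}
If $t_1>0$, $V(t_1,y)<\infty$ and $\liminf_{r\to0}\Theta_r(t_1,y)=0$, then $(t_1,y)$ is regular.
\end{lem}

\begin{proof}
For $r\le1$ let $\phi=\zeta(|v-y|)(r^2+|v-y|^2)^{-\k/2}$, $P(t)=1+\int f\phi$ and $s=r+|v-y|$. Then $P_r(t,y)\le CP(t)$ and $|\nabla^k\phi|\le Cs^{-\k-k}$.

In \eqref{weak}, the pairs with $|z|\ge\frac14\max(s,s_*)$ contribute at most $Cr^{-2}P^2$. The other pairs contribute at most
$$C\int_{B_1(y)}f\,s^{-\k}\Big(s^{-2}\int_{B_{s/3}(v)}f_*|z|^{-\k}\d v_*\Big)\d v .$$
Use $|z|^{-\k}\le r^{-\k}+r^{2-\k}|z|^{-2}$, inequality \eqref{hardy}, and the bound $Cs^\k P$ for the mass of $B_{s/3}(v)$. The expression in parentheses is then at most $C(r^{-2}P+\vartheta_r)$. Thus
$$|P'|\le CP\,(r^{-2}P+\vartheta_r).$$
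Now $P(t_1)\le E_0:=1+V(t_1,y)$. Hence there is $p\ge1$, independent of $r$, such that $P\le2E_0$ on $[t_1-r^2/p,t_1]$ whenever $\Theta_r$ is small.

Rescale about $(t_1,y)$ with parameters $(r,p)$. On $J=[-1,0]$ we have $\tilde P_1\le E$ and $\tilde\A\ge\lambda\,\mathrm{Id}$ on $B_1$, with $E,\lambda$ independent of $r$. Also $\int_J\int_{B_1}|\nabla\tilde f^{1/2}|^2\le4\Theta_r$. Choose $\ell=\ell(E)$ so that the mean of $\tilde f^{1/2}$ on $B_1$ is at most $\sqrt\ell/2$. Poincar\'e's inequality gives $\int_J\int_{B_1}\tilde f\ind_{\tilde f>\ell}\le C\Theta_r$. Lemma \ref{wdg}(i) applies for a suitable $r$.
\end{proof}

\subsection{Absence of singular points}

\begin{proof}[End of the proof of Theorem \ref{main}]
By (A3) and Section \ref{s4}, it suffices to show that every point with $t>0$ is regular. Fix $t_1>0$ and $\varrho\ge6$.

\emph{Step 1: a regular shell.} For $|y|=\rho$,
$$V(t_1,y)\le C+C\sum_{j\ge0}2^j\int_{||v|-\rho|\le2^{-j}}f(t_1)\ind_{f(t_1)>2^j}\d v .$$
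The integral of the right side over $\rho\in(\varrho,\varrho+1)$ is finite, because $f(t_1)\in L\log L$. Also, as $r\to0$,
$$\int_\varrho^{\varrho+1}\sup_{|y|=\rho}\Theta_r(t_1,y)\d\rho\le2r^{1-\k}\int_{t_1-r^2}^{t_1}i\d t\longrightarrow0 .$$
By Fatou's lemma and Lemma \ref{crit}, there is $\rho\in(\varrho,\varrho+1)$ such that $(t_1,y)$ is regular for all $|y|=\rho$. By compactness, $f$ is bounded on $[t_1-\tau,t_1]\times\{||v|-\rho|\le3\sigma\}$ for some $\tau\in(0,t_1)$ and $\sigma\in(0,1)$.

\emph{Step 2: a regular time.} Let $t_0\in(t_1-\tau,t_1)$ be a Lebesgue point of $i$ with $i(t_0)<\infty$. For $|y|\le\rho+2\sigma$ we have $V(t_0,y)<\infty$ and $\Theta_r(t_0,y)\le Cr^{2-\k}$. So all these points $(t_0,y)$ are regular.

\emph{Step 3: continuation.} Let $t_*\in(t_0,t_1]$ be the largest time such that $[t_0,t_*)\times\overline B_{\rho+2\sigma}$ consists of regular points. By (A3), $f$ is classical on $(t_0,t_*)\times B_{\rho+2\sigma}$. After rescaling with parameters $(\rho+\sigma,1)$, the hypotheses of the first part of Proposition \ref{fish} hold, with constants uniform up to $t_*$. By Gronwall's lemma, $\int_{B_\rho}|\nabla\sqrt f|^2$ stays bounded as $t\uparrow t_*$.

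It follows that $f(t_*)\in L^3(B_\rho)$. For $|y|<\rho$ we therefore have $V(t_*,y)<\infty$ and $\Theta_r(t_*,y)\le C_yr^{2-\k}$. By Lemma \ref{crit} and Step 1, all points of $\{t_*\}\times\overline B_{\rho+2\sigma}$ are regular. The regular set is open, so $t_*=t_1$. Since $t_1$ and $\varrho$ are arbitrary, the proof is complete.
\end{proof}

\appendix
\section{Known results}\label{app}

\noindent(A1) \emph{$H$-solutions.} For $-3\le\g<-2$ and $0\le f_{\rm in}\in L^1_2\cap L\log L$, Villani \cite{Vi} constructed a global $H$-solution. Its mass is conserved, its energy and entropy are bounded by their initial values, and its entropy dissipation is integrable in time. Desvillettes \cite{De} proved that every $H$-solution satisfies $\int_0^T\!\int\langle v\rangle^\g|\nabla\sqrt f|^2<\infty$ for all $T$, and is a solution in the sense of distributions.

\smallskip\noindent(A2) \emph{Coercivity.} Under the bounds of Definition \ref{def}, $\int f\log_+f\le C$ and $\A\ge c\langle v\rangle^\g\mathrm{Id}$, with constants depending only on $\g$ and $H_0$; see \cite[Section 3.1]{Si}. In particular $t\mapsto f(t)$ is weakly continuous in $L^1(\R^3)$.

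\smallskip\noindent(A3) \emph{Bounded solutions are classical.} If a weak solution is locally bounded on $J\times B_\rho$, with $J$ open and $\rho\ge3$, then it is classical there. This is standard parabolic theory; see \cite[Appendix A.1]{GIJV}. Indeed, $\A$ is then locally bounded and elliptic, $\bm b$ is locally bounded, and $\nabla f\in L^2_{\rm loc}$. So $f$ is H\"older continuous. The coefficients are continuous in $t$ and at least as regular in $v$ as $f$, so Schauder estimates in $v$ can be iterated. Positivity follows from the strong maximum principle, since $M_3\ge\frac23$.

\smallskip\noindent(A4) \emph{The inequality of Guillen and Silvestre} \cite{GS}. If $F$ is smooth, positive and even on $\mathbb S^2$, and $\Omega_k=(e_k\times\sigma)\cdot\nabla_\sigma$, then
$$\int_{\mathbb S^2}F\sum_{i,k}|\Omega_i\Omega_k\log F|^2\d\sigma\ge\frac{19}4\int_{\mathbb S^2}F\sum_k|\Omega_k\log F|^2\d\sigma .$$

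\smallskip\noindent(A5) \cite[Lemma 6.1]{Gi}. Let $u\ge0$ be bounded on $[0,1]$, with $u(s)\le\frac12u(s')+\Lambda(s'-s)^{-N}$ for all $s<s'$. Then $u(s)\le C_N\Lambda(1-s)^{-N}$.

\smallskip\noindent(A6) \cite[Lemma 7.1]{Gi}. Let $\Lambda,C\ge1$ and $\sigma>0$, and let $x_k\ge0$ satisfy $x_{k+1}\le\Lambda C^kx_k^{1+\sigma}$ whenever $x_k\le1$. If $x_1\le c(C,\sigma)\Lambda^{-1/\sigma}$, then $x_k\to0$.

\end{document}
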